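\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\OPT{\mathrm{OPT}}
\def\FR{\mathrm{FR}}
\def\DR{\mathrm{DR}}
\def\SR{\mathrm{SR}}
\def\eps{\varepsilon}

\title{Nearly Optimal Rounding of Dynamic Relaxations\\ for Online Bipartite Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider \emph{online bipartite matching} (OBM) with independent arrivals from known distributions and arbitrary time-dependent edge weights. We give a polynomial-time policy that earns at least $0.821$ times the value of the optimal policy; the best published guarantee is $0.678$. Earlier policies round the dynamic linear program of Torrico and Toriello. We show that no guarantee relative to that program can reach $0.808$, and we round a stronger relaxation whose solutions are fractional online policies. Our main tool is an online rounding scheme that selects every edge of an arbitrary fractional matching with probability more than $0.821$ times its value. The best published ratio is $0.68$, and no scheme can exceed $2\sqrt2-2\approx0.828$. We prove that this last constant also limits every linear relaxation of polynomial size. Because $0.821$ exceeds the optimal competitive ratio of the i.i.d.\ cardinality model, our policy answers a question of Manshadi, Oveis Gharan and Saberi.
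\end{abstract}

\section{Introduction}

A platform that sells advertising space or dispatches vehicles must commit its resources to customers before it knows who will come next. \emph{Online bipartite matching} (OBM) is the basic model of this situation. One side of a bipartite graph, the \emph{ads}, is given in advance. The nodes of the other side, the \emph{impressions}, arrive one at a time, and each must be matched or discarded on arrival. When impressions are drawn independently from known distributions, the best policy solves a dynamic program with exponentially many states. Its value is PSPACE-hard to approximate within some constant \cite{ppsw}, and APX-hard even for i.i.d.\ arrivals and the cardinality objective \cite{ty}. The central computational question is how much of this value an efficient policy can secure.

The usual approach is to solve a relaxation and turn its solution into a policy. Torrico and Toriello \cite{tt} introduced a time-indexed linear program (LP) for this purpose. They asked how far further valid inequalities could tighten it, and they called for a worst-case analysis of the policy they derived from it. Their LP later became the basis of a series of approximation algorithms \cite{ppsw,sw,bdm,nsw,bdpsw}, whose guarantees rose from $0.51$ to $0.678$.

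Two things hold this approach back. The first is that the LP enforces ad capacities only in expectation. The second is that rounding creates correlation. If a policy turns to one ad because another is taken, then ads tend to be taken together, and later impressions suffer. Known general-purpose schemes control this effect by largely refusing to substitute one ad for another, and they lose many matches as a result.

\subsection{Contribution}

Our main result is a polynomial-time policy that earns at least $0.821$ times the optimal policy's value, for arbitrary edge weights and independent, not necessarily identical, arrivals (Theorem \ref{thm:main}). Three comparisons explain the significance of this number.
\begin{itemize}
\item No policy can guarantee $0.808$ times the value of the LP of \cite{tt} (Proposition \ref{prop:gap}). The result is therefore out of reach of any analysis against that LP.
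\item It exceeds $1-e^{1-e}\approx0.8206$, the optimal competitive ratio for i.i.d.\ arrivals and the cardinality objective \cite{cgpv,dfm}. Manshadi, Oveis Gharan and Saberi \cite{mos} asked whether an efficient policy can approximate the optimal policy better than the best possible competitive ratio. The answer is yes.
\item It is within one percent of $2\sqrt2-2\approx0.8284$. We show that no LP of polynomial size approximates the achievable matching probabilities better than this, whatever inequalities and extra variables it uses (Theorem \ref{thm:lp}).
\end{itemize}

The core of the paper is an online rounding scheme for arbitrary fractional matchings, with ratio above $0.821$ (Theorem \ref{thm:round}). The best published ratio is $0.68$ \cite{hlrv}, and $2\sqrt2-2$ is an upper bound \cite{nsw}. The scheme does substitute ads for one another. To control correlation, it stores the path of a martingale that leads from the ads' marginal availabilities to their realized status, and it rewrites this whole path after each arrival.

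We apply the scheme to a nearly optimal \emph{fractional online policy}, computed by nested simulation. The rounding is fast, but the simulation takes polynomial time of very high degree. The policy is thus a statement about approximability rather than a practical method.

Section \ref{sec:model} defines the model and the relaxations. Section \ref{sec:round} develops the rounding scheme. Section \ref{sec:frac} builds the policy and proves the limits on relaxations, and Section \ref{sec:conc} lists open problems. One elementary inequality is proved in the Appendix.

\subsection{Literature Review}

Karp, Vazirani and Vazirani \cite{kvv} introduced OBM with adversarial arrivals, and Feldman et al.\ \cite{fmmm} began the study of the i.i.d.\ model. Most later work compares a policy with the offline optimum. For the cardinality objective, D\"utting, Feldman and Molina \cite{dfm} recently matched the upper bound $1-e^{1-e}$ of \cite{cgpv} asymptotically, with a policy that does not run in polynomial time. With edge weights and non-identical distributions, no competitive ratio above $1/2$ is possible.

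Papadimitriou et al.\ \cite{ppsw} proposed the optimal policy as the benchmark and obtained $0.51$. This was improved to $0.526$ \cite{sw}, $1-1/e$ \cite{bdm}, $0.652$ \cite{nsw} and $0.678$ \cite{bdpsw}. For two stages of batched arrivals, Pollner, Saberi and Wikum \cite{psw} give optimal roundings of the fractional relaxation, with ratio $2\sqrt2-2$ for edge weights.

Martingales that move two coordinates at a time come from pipage and dependent rounding \cite{as,gkps,cvz}. Charging an ad more as its load grows is an idea of \cite{nsw}, and discarding ads to preserve negative dependence is used in \cite{bdm,bdpsw}. Our method for the fractional problem follows Cetin, Chen and Goldberg \cite{ccg} and Zhang and Jaillet \cite{zj}, who evaluate first-order methods recursively along the realized scenario. We need a multiplicative guarantee for unbounded weights, so we include a full proof.

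\section{Model Description and Preliminaries}\label{sec:model}

There is a set $V$ of ads, a set $N$ of impression types, and stages $t=1,\dots,T$, which we count forward. In stage $t$ an impression of type $\omega_t$ appears. The types are independent, and $\omega_t=i$ with known probability $\rho_i^t$. Matching this impression to an unmatched ad $j$ earns $w_{ij}^t\ge0$. The model of \cite{tt} is the case $\rho_i^t=1/|N|$. We write $\OPT$ for the largest expected reward of an online policy.

Running times count operations on real numbers. These include flipping a biased coin and evaluating or inverting the functions $e^y$ and $ye^{-y}$.

\subsection{Relaxations}

Let $z_{ij}^t$ be the probability that a policy matches type $i$ to ad $j$ in stage $t$, and let $Q$ be the polytope of achievable vectors $z$. The \emph{dynamic relaxation} of \cite{tt} maximizes $w\cdot z$ over $z\ge0$ subject to
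\begin{equation}\label{eq:dr}
\sum_{j\in V}z_{ij}^t\le\rho_i^t,\qquad z_{ij}^t\le\rho_i^t\Bigl(1-\sum_{\tau<t}\sum_{k\in N}z_{kj}^\tau\Bigr).
\end{equation}
Call its value $\DR$. The \emph{static relaxation}, with value $\SR$, replaces the second family by $\sum_{i,t}z_{ij}^t\le1$.

A \emph{fractional policy} assigns amounts $q_j^t\ge0$, depending only on $\omega_1,\dots,\omega_t$, such that on every realization
\begin{equation}\label{eq:frac}
\sum_{j\in V}q_j^t\le1\quad\text{for all }t,\qquad\sum_{t=1}^Tq_j^t\le1\quad\text{for all }j.
\end{equation}
Its value is $\EE\sum_{j,t}w_{\omega_tj}^tq_j^t$, and $\FR$ denotes the largest such value. We have
\begin{equation}\label{eq:chain}
\OPT\le\FR\le\DR\le\SR\le4\,\OPT.
\end{equation}
For the second inequality, $z_{ij}^t=\EE[q_j^t1_{\{\omega_t=i\}}]$ satisfies \eqref{eq:dr} by independence. For the third, sum the second family of \eqref{eq:dr} over $i$ at $t=T$. For the last, offer an impression of type $i$ in stage $t$ to ad $j$ with probability $z_{ij}^t/(2\rho_i^t)$; each ad then stays free with probability at least $1/2$.

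\subsection{Relevant Previous Work}

In the \emph{online rounding} problem of Naor, Srinivasan and Wajc \cite{nsw}, a fixed but unknown sequence $q^1,q^2,\dots$ satisfying \eqref{eq:frac} is revealed one vector at a time. On seeing $q^t$, a scheme must match impression $t$ or discard it. The scheme has \emph{ratio} $\alpha$ if it matches $t$ to $j$ with probability at least $\alpha q_j^t$, for every $j$, every $t$ and every sequence.

Ratios of $0.652$ \cite{nsw} and $0.68$ \cite{hlrv} are known, and certain sequences with two positive entries per vector can be rounded without loss \cite{bnw}. No ratio exceeds
\[
\kappa:=2\sqrt2-2,
\]
the positive root of $\kappa+\kappa^2/4=1$ \cite{nsw}. The reason is that among many half-used ads, some two are both taken with probability at least about $\alpha^2/4$, and the next impression may ask for exactly those two.

\section{Online Rounding}\label{sec:round}

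Give the sign $\sigma_a=+1$ to each node $a$ on one side of the bipartition, and $\sigma_a=-1$ to each node on the other. A vector $d$ indexed by the nodes is \emph{admissible} if its \emph{signed entries} $\sigma_ad_a$ include at most one positive number and at most one negative number. Two coordinates can therefore change together only in opposite directions if they are on the same side, and only in the same direction if they are on different sides.

A \emph{rounding process} for a vector $v$ is a finite binary tree labeled by vectors with entries in $[0,1]$. The root has label $v$, and the leaves have integral labels. The children of a vertex with label $\xi$ have labels $\xi+h_-d$ and $\xi+h_+d$, where $h_-<0<h_+$ and $d$ is admissible (possibly zero). We descend from the root with the probabilities that give each step mean zero. The resulting random \emph{path} records $d$, $h_-$, $h_+$ and the outcome of each step.

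The following lemma shows how to match an edge and still have a rounding process afterwards.

\begin{lemma}\label{lem:move}
Consider a rounding process for $v$ and nodes $a,b$ on different sides, with $v_a=p$ and $v_b=u$. Suppose $p',u',\delta\ge0$ satisfy
\begin{equation}\label{eq:move}
\delta+p'\le p,\qquad\delta+u'\le u,\qquad\delta+p'u'\le pu.
\end{equation}
Let $v'$ be $v$ with $p,u$ replaced by $p',u'$. Then $v'$ has a rounding process, at most seven steps deeper, that can be coupled with the given one so that the leaf labels $F$ and $F'$ satisfy:
\begin{enumerate}
\item[(i)] $F'\le F$;
\item[(ii)] on an event of probability $\delta$, we have $F_a=F_b=1$ and $F'_a=F'_b=0$.
\end{enumerate}
Given the old path, the new path and the event can be sampled in time linear in the path's length.
\end{lemma}

\begin{proof}
We descend the given tree, and now let $p,u$ denote the current values of coordinates $a,b$. Along the way we update $p',u',\delta$ so that they are non-negative martingales and always satisfy \eqref{eq:move}. The new process shows $p',u'$ in place of $p,u$.

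We use two other forms of the third constraint in \eqref{eq:move}. If the first constraint is tight, the third is equivalent to
\begin{equation}\label{eq:prod}
p(1-u)\le p'(1-u').
\end{equation}
If the first two are tight and $\delta>0$, it is equivalent to $\delta\le p+u-1$.

\emph{Update rules.} When $p,u$ change by $\Delta p,\Delta u$, we respond by one of the following rules. A rule stays in force until its stopping condition holds.
\begin{enumerate}
\item If $\delta>0$ and the first two constraints are slack, keep $p'/p$ and $u'/u$ fixed and set $\Delta\delta=\delta(\Delta p/p+\Delta u/u)$. Stop when $\delta=0$ or one of these constraints becomes tight.
\item If $\delta>0$, $\delta+p'=p$ and $0<u'<u-\delta$, keep $p'/p$, $\delta/p$ and $(1-u')/(1-u)$ fixed. Stop when $\delta=0$, $u'=0$ or $u'=u-\delta$.
\item If $\delta>0$, $\delta+p'=p$ and $u'=0$, set $\Delta\delta=\delta(\Delta p/p+\Delta u/u)$ and keep $p'=p-\delta$ and $u'=0$. Stop when $\delta=0$.
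\item If the first two constraints are tight and $0<\delta<p+u-1$, keep them tight and keep $\delta$ fixed. Stop when $\delta=p+u-1$.
\item If the first two constraints are tight and $0<\delta=p+u-1$, keep $\delta=p+u-1$, $p'=1-u$ and $u'=1-p$. Stop when $\delta=0$.
\item If $\delta=0$, keep $\delta=0$ and keep $p'/p$ and $u'/u$ fixed.
\end{enumerate}
Rules 2 and 3 have mirror images with $a$ and $b$ exchanged. If a denominator is zero, the coordinate in question is integral and never moves again, and we leave the numerator unchanged. Some rule applies to every solution of \eqref{eq:move}. When a rule stops we switch to an applicable rule with a larger number, which always exists. Rule 3 is followed by Rule 6, so there are at most four switches on any path.

\emph{The rules preserve \eqref{eq:move}.} Admissibility gives $\Delta p\,\Delta u\ge0$. Under Rules 1 and 3, both $pu$ and $p'u'$ are multiplied by $(1+\Delta p/p)(1+\Delta u/u)$, and $\delta$ is multiplied by a factor that is no larger. So the third constraint persists. Under Rule 3 it reads $\delta\le pu$, which also gives $p'\ge0$ and the second constraint. Rule 2 multiplies both sides of \eqref{eq:prod} by the same factor. Rules 4 and 5 maintain $\delta\le p+u-1$, which also gives $p',u'\ge0$. All other requirements are either kept by the rule itself or protected by its stopping condition.

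\emph{The rules preserve admissibility.} Under Rules 1, 2, 4 and 6, $\Delta p'$ and $\Delta u'$ are non-negative multiples of $\Delta p$ and $\Delta u$, respectively. Rule 5 exchanges the signed entries of $a$ and $b$. Under Rule 3, $\Delta u'=0$ and
\[
\Delta p'=(1-\delta/p)\,\Delta p+(\delta/u)(-\Delta u),
\]
so the new signed entry of $a$ is a non-negative combination of the two old ones. In no case does the number of positive or of negative signed entries grow.

\emph{Steps.} A step of the given process moves to one end of a segment. Under the current rule, $p',u',\delta$ are affine along this segment. Shorten the segment on each side to the first point, if any, where the stopping condition holds, and take a mean-zero step to one of the two new ends. If we land inside the original segment, switch rules and repeat from there. We eventually reach an end of the original segment. Since the position is a martingale, each end is reached with its original probability. The switches add at most four steps to a path.

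\emph{Leaves.} At a leaf of the given tree, $p,u\in\{0,1\}$. With probability equal to the current $\delta$, declare the event in (ii) and move $(p',u')$ to $(0,0)$. Otherwise divide $(p',u')$ by $1-\delta$. This step is admissible and has mean zero, and by \eqref{eq:move} it keeps $p'\le p$ and $u'\le u$. Then round $p'$ and $u'$ to integers, with one mean-zero step each. This gives (i). If $\delta>0$ at the leaf then $p=u=1$, and $\delta$ is a martingale, which gives (ii).

Finally, suppose the old path is given. The probability of reaching a specified end of a segment is an affine function of the position. Bayes' rule therefore gives the conditional probabilities of each shortened step in constant time.
\end{proof}

Our schemes maintain a vector $v$ of \emph{availabilities} and one random path of a rounding process for $v$. The tree itself is never stored. The invariant is that every node with leaf value one is unmatched. A new node enters as a coordinate that is constantly one, and a coordinate that is no longer needed can be deleted.

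A \emph{move} of size $\delta$ applies Lemma \ref{lem:move} and matches $a$ to $b$ when the event in (ii) occurs. This preserves the invariant. Hence any sequence of moves chosen independently of the stored path produces a matching in polynomial time, and each move matches its edge with probability equal to its size. What remains is the deterministic task of finding numbers that satisfy \eqref{eq:move}. We first illustrate this in a setting where edges arrive individually.

\begin{proposition}\label{prop:edge}
If the edges of a fractional bipartite matching are revealed one at a time, together with the sides of their endpoints, they can be rounded online with ratio $3/4$.
\end{proposition}

\begin{proof}
Let $f(d)=1-d$ on $[0,1/2]$ and $f(d)=\sqrt{3/4-d}$ on $[1/2,3/4]$, so that $-f'=\max\{1,1/(2f)\}$. Keep a node of fractional degree $y$ at availability $f(3y/4)$. For an edge of value $q$, make a move of size $3q/4$. As the arguments of $p$ and $u$ increase at unit speed, each of $p,u$ falls at rate at least one, and $pu$ falls at rate at least $u/(2p)+p/(2u)\ge1$. Thus \eqref{eq:move} holds.
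\end{proof}

\subsection{Rounding an Impression}

When all edges of an impression appear together, we can choose the order of the moves, and this gives a much better ratio. Set
\[
c=0.465,\qquad\alpha=c(1-\ln c)=0.82105\ldots,\qquad s=1-\alpha>0.1789.
\]

\begin{theorem}\label{thm:round}
There is a polynomial-time online rounding scheme that matches impression $t$ to ad $j$ with probability $\alpha q_j^t$, for all $j$ and $t$ and every sequence satisfying \eqref{eq:frac}.
\end{theorem}

Define the increasing convex function
\[
\varphi(d)=\begin{cases}d,&d\le c,\\ c\,e^{d/c-1},&d\ge c.\end{cases}
\]
It satisfies $\varphi'=\max\{1,\varphi/c\}$ and $\varphi(\alpha)=1$. Before stage $t$, ad $j$ will have availability $1-\varphi(d_j)$, where $d_j=\alpha\sum_{\tau<t}q_j^\tau$. We call one minus the availability the ad's \emph{level}.

Fix a stage, and call $\delta_j=\alpha q_j^t$ the \emph{demand} of ad $j$. Write $\delta(S)=\sum_{j\in S}\delta_j$, so that $\delta(V)\le\alpha$. The impression enters with availability one. We need moves that match it to each $j$ with probability $\delta_j$, and that raise the level of $j$ from $x_j=\varphi(d_j)$ to $x_j'=\varphi(d_j+\delta_j)\le1$.

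We make two passes, visiting the ads above a threshold level $X$ first and the others second. For $X\in[c,1]$, define $P=P(X)\in(0,c]$ and a function $B$ by
\begin{equation}\label{eq:conj}
Pe^{-P/c}=Xe^{-X/c},\qquad B(y)=X-\varphi\bigl(\varphi^{-1}(X)-y\bigr).
\end{equation}
The function $P(X)$ is continuous and decreasing. The next lemma says that the first pass can serve a total demand of $1-P$.

\begin{lemma}\label{lem:first}
Let $X\in[c,1]$. Suppose some ads have demands $\hat\delta_j$ with sum $D\le1-P$, current levels $x_j$, and target levels $\hat x_j\le1$ such that
\begin{equation}\label{eq:first}
\hat x_j\ge x_je^{\hat\delta_j/c},\qquad\hat x_j-x_j\ge B(\hat\delta_j).
\end{equation}
Then a random sequence of moves matches each $j$ with probability $\hat\delta_j$, and always ends with each $j$ at level $\hat x_j$ and the impression at availability $1-D$.
\end{lemma}

\begin{proof}
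We first construct the curve that the impression's availability will follow. Let $E(y)=Xe^{(1-X-y)/c}$. Then $E(1-P)=P$ and $1\le E(0)\le ce^{1/c-1}$. The function $ae^{1/a-1}$ decreases from $ce^{1/c-1}$ to $1$ on $[c,1]$, so it equals $E(0)$ at some $a\in[c,1]$. Put $y_0=c(1/a-1)$, so that $E(y_0)=a$, and define
\[
\tau(y)=\begin{cases}1-ay/c,&0\le y\le y_0,\\ E(y),&y\ge y_0.\end{cases}
\]
The function $\tau$ is convex and decreasing, with $\tau'\ge-\tau/c$ and $\tau(0)=1$. Since $P\le c\le a$, we also have $\tau(1-P)=P$.

We claim that
\begin{equation}\label{eq:tauB}
\tau(y)+B(y)\ge1\qquad\text{for all }y\ge0.
\end{equation}
Let $y_1=c\ln(X/c)$. Then $B(y)=X(1-e^{-y/c})$ for $y\le y_1$, and $B(y)=X-c+y-y_1$ for $y\ge y_1$. At the point $1-X+y_1$, the function $\tau$ has value $c$ and slope $-1$. Its tangent there is $1-(X-c+y-y_1)$, which proves \eqref{eq:tauB} for $y\ge y_1$. For $y_0\le y\le y_1$, the sum $\tau+B=X+(E(0)-X)e^{-y/c}$ is non-increasing, so it is at least its value at $y_1$. On $[0,\min\{y_0,y_1\}]$ the sum is concave and at least one at both ends. This proves the claim.

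Let $g(y)=\min\{1-\tau(y),D\}$. This function is concave and non-decreasing, with $g(0)=0$. By concavity $1-\tau(y)\ge y$ on $[0,1-P]$, so $g(y)\ge y$ on $[0,D]$ and $g(D)=D$.

Take the ads in any order. If the ads before $j$ have total demand $y$, make a move of size $m_j=g(y+\hat\delta_j)-g(y)$ with
\[
p=1-g(y),\qquad p'=1-g(y+\hat\delta_j),\qquad u=1-x_j,\qquad u'=1-\hat x_j.
\]
The first constraint of \eqref{eq:move} is tight. The second holds because $m_j\le g(\hat\delta_j)\le B(\hat\delta_j)\le\hat x_j-x_j$. From $\tau'\ge-\tau/c$ we get $p'\ge pe^{-\hat\delta_j/c}$, and hence $p'\hat x_j\ge px_j$, which is \eqref{eq:prod}. So every order gives valid moves and the same final availabilities.

The set function $S\mapsto g(\hat\delta(S))$ is submodular, and the vectors $m$ given by the different orders are the vertices of its base polytope \cite{edmonds}. The vector $\hat\delta$ lies in this polytope, because $\hat\delta(S)\le g(\hat\delta(S))$ with equality for the full set. We can therefore write $\hat\delta$ as a convex combination of these vertices in polynomial time \cite{gls}. Draw the order from this combination.
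\end{proof}

The second pass starts from availability $P$ and must serve a demand of at most $\alpha-(1-P)=P-s$. It relies on the following inequality in one variable, proved in the Appendix. This is the only place where the numerical value of $c$ matters.

\begin{lemma}\label{lem:num}
Let $X\in[c,1]$, $P=P(X)$ and $k=X/c$. If $P>s$, then $X<1$, $kP<1$, and
\[
P-s\le(1-X)\min\Bigl\{\int_0^P\frac{dy}{1-ky},\ \frac{P}{1-P}\Bigr\}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:round}]
\emph{The threshold.} Let $\xi_j=\max\{x_j',c\}$. Let $X$ be the smallest number in $[c,1]$ with $\delta(\{j:\xi_j>X\})\le1-P(X)$. It exists because the left side is right-continuous and vanishes at $X=1$. Put $P=P(X)$ and $D=\min\{\delta(V),1-P\}$. Then
\[
\delta(\{j:\xi_j>X\})\le D\le\delta(\{j:\xi_j\ge X\}).
\]
The second inequality is trivial if $X=c$, and otherwise follows from the minimality of $X$.

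Assign demand to the first pass in decreasing order of $\xi_j$ until the total is $D$, and assign the rest to the second pass. Ads with zero demand are ignored. Ads in the first pass have $\xi_j\ge X$, and ads in the second have $x_j'\le X$. At most one ad $\ell$ is split between the passes. Write its demand as $\hat\delta_\ell+\bar\delta$, where $\bar\delta$ belongs to the second pass, and let $\bar\delta=0$ if no ad is split.

\emph{First pass.} For an ad that lies wholly in this pass, take $\hat\delta_j=\delta_j$ and $\hat x_j=x_j'$. The first condition in \eqref{eq:first} follows from $\varphi'\ge\varphi/c$. If $X>c$, the second follows from $x_j'\ge X$ and the convexity of $\varphi$. If $X=c$, it follows from $B(y)=y$ and $\varphi'\ge1$.

For the split ad take $\hat x_\ell=x_\ell'-\bar\delta$. Since $\varphi'\ge1$ and $B'\ge1$,
\[
\hat x_\ell\ge\varphi(d_\ell+\hat\delta_\ell)\ge x_\ell e^{\hat\delta_\ell/c},\qquad
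\hat x_\ell-x_\ell\ge B(\delta_\ell)-\bar\delta\ge B(\hat\delta_\ell).
\]
So Lemma \ref{lem:first} applies. If $D=\delta(V)$, the stage is complete. Otherwise the impression has availability $P$, and the remaining demand $R$ satisfies $0<R\le P-s$.

\emph{Second pass.} Let $k=X/c$ and
\[
H(p)=(1-X)\int_0^p\frac{dy}{1-ky},\qquad0\le p\le P.
\]
Lemma \ref{lem:num} gives $H(P)\ge R$. Also $H'\le1$, because $p\le c$. Visit the ads that lie wholly in this pass, in any order. For ad $j$, make a move of size $\delta_j$ that raises its level to $x_j'$ and lowers the impression's availability from $p$ to the $p'$ with $H(p')=H(p)-\delta_j$.

The first two constraints of \eqref{eq:move} follow from $H'\le1$ and $\varphi'\ge1$. For the third, let $y$ run from $0$ to $\delta_j$, and put $x=\varphi(d_j+y)\le X$ and $\pi=H^{-1}(H(p)-y)\le c$. Then
\[
-\frac{d}{dy}\bigl[\pi(1-x)\bigr]\ \ge\ \frac{(1-k\pi)(1-x)}{1-X}+\frac{\pi x}{c}
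\ =\ 1+\frac{(X-x)(1-\pi/c)}{1-X}\ \ge\ 1.
\]
Integrating gives $pu-p'u'\ge\delta_j$.

It remains to finish the split ad. The impression's availability $p$ now satisfies $H(P)-H(p)=R-\bar\delta$. Consider
\[
K(y)=\frac{(1-X)y}{1-y}+H(P)-H(y),\qquad0\le y\le P.
\]
The derivative of $K$ has the sign of $y(2-k-y)$, so the minimum of $K$ is at $0$ or at $P$. Both values are at least $R$ by Lemma \ref{lem:num}. Hence $K(p)\ge R$, which says that $\bar\delta\le(1-X)p/(1-p)$, or $\bar\delta\le p(1-X+\bar\delta)$. Ad $\ell$ has availability $u=1-x_\ell'+\bar\delta\ge1-X+\bar\delta$, so $\bar\delta\le pu$. A move of size $\bar\delta$ with $p'=0$ and $u'=1-x_\ell'$ therefore satisfies \eqref{eq:move}.

Every ad is now at level $x_j'$, whichever order was drawn, and has been matched in this stage with probability $\delta_j$. We delete the impression's coordinate and proceed to the next stage. Each stage makes at most $|V|+1$ moves, so the stored path has length $O(|V|T)$.
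\end{proof}

\section{The Fractional Relaxation}\label{sec:frac}

A fractional policy does not observe the outcomes of the rounding. We can therefore condition on the arrivals and apply Theorem \ref{thm:round}, which gives $\OPT\ge\alpha\,\FR$. This section makes the resulting policy efficient, and then shows that little more can be expected of a relaxation.

\subsection{Policy Design}

\begin{proposition}\label{prop:solve}
For each fixed $\eps>0$, a randomized fractional policy of value at least $(1-50\eps)\FR$ can be executed in polynomial time.
\end{proposition}

\begin{proof}
Assume that $1/\eps\ge2$ is an integer, and set $L=\eps^{-2}$ and $\eta=\eps^3$. We first remove some edges so that each ad has a well-defined weight scale. We then replace the ad capacities by penalties at that scale, and run a constant number of Frank--Wolfe iterations \cite{fw}.

\emph{Removing edges.} Initially call every triple $(i,j,t)$ \emph{heavy}. Let $A_i^t$ consist of the $L$ ads $j$ of largest weight $w_{ij}^t$ among those with $(i,j,t)$ heavy, or of all of them if there are fewer. Ties are broken by index. Say that $j$ is \emph{hit} in stage $t$ if $j\in A_{\omega_t}^t$, and let $N_j$ be the number of hits of $j$. While some ad has $\EE N_j>2$, relabel its heavy triple of least weight as \emph{light}, and update the sets.

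A relabeling at $j$ lowers $\EE N_j$ by at most one, and does not lower this quantity for any other ad. So in the end $\EE N_j\le2$ for all $j$, and $\EE N_j>1$ if $j$ has a light triple. Let $m_j$ be the largest light weight at $j$, or zero if there is none. Let $W_j$ be the total weight of the hits of $j$. Heavy weights at $j$ are at least $m_j$, so $m_j\le\EE W_j$. The vector $z_{ij}^t=\rho_i^t1_{\{j\in A_i^t\}}/L$ is feasible for the static relaxation, so $\sum_j\EE W_j\le L\cdot\SR$. Put $M_j=m_j+W_j$ and $\mu=\sum_j\EE M_j$. By \eqref{eq:chain},
\begin{equation}\label{eq:mu}
\eta\mu\le8\eps\,\FR.
\end{equation}

Call a triple \emph{allowed} if it is light or $j\in A_i^t$. On any realization, the allowed weights at $j$ are at most $M_j$. If $(i,j,t)$ is not allowed, then $A_i^t$ contains $L$ ads of weight at least $w_{ij}^t$.

Take an optimal fractional policy. In each stage, spread the amount it places on triples that are not allowed evenly over $A_{\omega_t}^t$, but omit the share of any ad that has already been hit $1/\eps$ times. This adds at most $\eps$ to each ad's load. By Markov's inequality and independence, a share is omitted with probability at most $2\eps$. The expected loss is thus at most $2\eps\sum_j\EE W_j/L\le8\eps\,\FR$. Dividing by $1+\eps$, we obtain a fractional policy $q^*$ that uses only allowed triples and has value at least $(1-9\eps)\FR$.

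\emph{Penalties.} A \emph{plan} is a non-anticipative $q\ge0$ that uses only allowed triples and satisfies $\sum_jq_j^t\le1$. Its loads $y_j=\sum_tq_j^t$ may exceed one. Let $\psi(0)=0$ and $\psi'(y)=\min\{1,(y-1)^+/\eta\}$, and define the concave function
\[
\Phi(q)=\EE\Bigl[\sum_{j,t}w_{\omega_tj}^tq_j^t-\sum_jM_j\psi(y_j)\Bigr].
\]
Then $\Phi(q^*)$ is the value of $q^*$. A plan becomes a fractional policy if we stop assigning to an ad once its load reaches one. Since $(y-1)^+\le\psi(y)+\eta$, this policy has value at least $\Phi(q)-\eta\mu$.

With the inner product $\langle g,q\rangle=\EE\sum_{j,t}g_j^tq_j^t$, the gradient of $\Phi$ on non-anticipative vectors is
\[
g_j^t=w_{\omega_tj}^t-\EE\bigl[M_j\psi'(y_j)\mid\omega_1,\dots,\omega_t\bigr].
\]
To estimate it, expand $M_j$ into the part known at stage $t$ and one term for each possible future hit. This writes the conditional expectation as a non-negative combination of conditional means of $\psi'(y_j)\in[0,1]$, given the history and at most one future type. The coefficients are known and sum to $\EE[M_j\mid\omega_1,\dots,\omega_t]$. Estimate each mean from $(T/\eta)^2$ simulated continuations. The resulting $\hat g$ is non-anticipative and satisfies
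\begin{equation}\label{eq:err}
\hat g_j^t\le w_{\omega_tj}^t,\qquad\EE\sum_{j,t}|\hat g_j^t-g_j^t|\le\eta\mu.
\end{equation}

\emph{An improving direction.} We build a plan $r$ by an ascending auction, in the spirit of \cite{dgs}. Each ad has a price, initially zero, which is charged only on light triples. In stage $t$, find the allowed ad that maximizes $\hat g_j^t$ minus the charge. If this surplus is positive, set $r_j^t=1$, and if in addition the triple is light, raise the price of $j$ by $\eta m_j$.

Let $U_t\ge0$ be the surplus obtained in stage $t$. Every allowed $\hat g_j^t$ is at most $U_t$ plus the final price of $j$. By \eqref{eq:frac}, the sum $\sum_{j,t}\hat g_j^tq_j^{*t}$ is therefore at most $\sum_tU_t$ plus the sum of the final prices. On the other hand, $\sum_{j,t}\hat g_j^tr_j^t$ equals $\sum_tU_t$ plus all charges, and the charges for $j$ total at least its final price minus $\eta m_j$. Hence
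\begin{equation}\label{eq:auction}
\langle\hat g,r\rangle\ge\langle\hat g,q^*\rangle-\eta\mu.
\end{equation}
A light triple is chosen only while the price is below $m_j$. So the load of $j$ under $r$ is at most $1/\eta+N_j$.

\emph{Iteration.} Start from $q=0$, and repeatedly replace $q$ by $q^+=(1-\gamma)q+\gamma r$, where $\gamma=\eta^4$. All iterates obey the same load bound as $r$. We have $\EE N_j^2\le16$, even conditionally on the type in one stage. Expanding $M_j$ as before gives $\sum_j\EE[M_j(1/\eta+N_j)^2]\le(1/\eta+4)^2\mu\le4\mu/\eta^2$. Since $\psi'$ is $(1/\eta)$-Lipschitz,
\[
\Phi(q^+)\ge\Phi(q)+\gamma\langle g,r-q\rangle-2\gamma\eta\mu.
\]
Concavity gives $\langle g,q^*-q\rangle\ge\Phi(q^*)-\Phi(q)$. Using \eqref{eq:err} and \eqref{eq:auction}, and averaging over the simulations,
\[
\EE[\Phi(q^*)-\Phi(q^+)]\le(1-\gamma)\,\EE[\Phi(q^*)-\Phi(q)]+4\gamma\eta\mu.
\]
After $J=\lceil\gamma^{-1}\ln(1/\eps)\rceil$ iterations the expected difference is at most $\eps\,\FR+4\eta\mu$. By \eqref{eq:mu}, the resulting fractional policy has value at least $(1-10\eps)\FR-5\eta\mu\ge(1-50\eps)\FR$.

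\emph{Execution.} Attach an independent random seed to each pair of an iteration and a history. Given all seeds, each iterate is a deterministic plan, as the analysis assumes. We draw a seed only when it is first needed, and then store it. To evaluate an iterate along one history, it suffices to evaluate the previous iterate along that history and along polynomially many simulated ones. The recursion has depth $J$, so the total time is $(|N||V|T/\eps)^{O(J)}$.
\end{proof}

\begin{theorem}\label{thm:main}
For OBM with independent arrivals and arbitrary non-negative weights, there is a randomized polynomial-time policy with expected reward at least $0.821\,\FR\ge0.821\,\OPT$.
\end{theorem}

\begin{proof}
Run the policy of Proposition \ref{prop:solve} with $\eps=10^{-6}$, and round it by Theorem \ref{thm:round} with independent coins. Given the arrivals and the seeds, the sequence $q^1,\dots,q^T$ is fixed. The expected reward is therefore at least $\alpha(1-50\eps)\FR\ge0.821\,\FR$.
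\end{proof}

\subsection{Polyhedral Limits}

We first show that $\FR$ cannot be replaced by $\DR$ in Theorem \ref{thm:main}.

\begin{proposition}\label{prop:gap}
There is an instance with three ads and uniform i.i.d.\ arrivals in which $\OPT<0.808\,\DR$.
\end{proposition}

\begin{proof}
Let $|N|=n$ be a multiple of four, and let $T=2n+1$. For each ad $j$, set $z_{1j}^t=1/(3n)$ for $t\le2n$, and $z_{ij}^T=1/(3n)$ for every $i$. All other entries are zero. This point satisfies \eqref{eq:dr}.

Suppose a policy achieves $\beta z$. Let $G_k(t)$ be the probability that it makes at most $k$ matches in the first $t$ stages, and let $G=G_0+G_1$. For $t\le2n$ the expected number of matches is $\beta t/n$. Hence $G_0(n/4)\ge1-\beta/4$ and $G(n)\ge2-\beta$. Only type 1 is matched in these stages, so for $t<2n$,
\[
G_0(t+1)\ge(1-\tfrac1n)G_0(t),\qquad G(t+1)\ge G(t)-\tfrac1nG_1(t)=(1-\tfrac1n)G(t)+\tfrac1nG_0(t).
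\]
Iterating the first inequality from $n/4$ and the second from $n$ gives
\[
G(2n)\ge(1-\tfrac1n)^n(2-\beta)+(1-\tfrac1n)^{7n/4-1}(1-\beta/4).
\]
The last impression is matched with probability $\beta$, so $G_2(2n)\ge\beta$. Since $G(2n)+G_2(2n)=3-2\beta$, we get $G(2n)\le3-3\beta$.

For $\beta=0.808$ the upper bound is $0.576$, while the lower bound tends to $1.192/e+0.798e^{-7/4}>0.577$. Thus $0.808z\notin Q$ for large $n$. As $Q$ is closed downward in the non-negative orthant, some non-negative weight vector separates $0.808z$ from $Q$.
\end{proof}

Adding inequalities may improve \eqref{eq:dr}, but we show that polynomially many cannot take it past $\kappa$. The \emph{size} of a polyhedron is the least number of inequalities in a system, possibly with extra variables, that projects onto it.

We use a theorem of Kothari, Meka and Raghavendra \cite{kmr}, which strengthens \cite{clrs}. For every $\eps>0$ there is $\gamma>0$ such that, for large $n$, every linear relaxation of Max-Cut on $n$ vertices of size less than $2^{n^\gamma}$ has integrality gap at least $2-\eps$. In this statement the feasible region does not depend on the edge weights.

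Let $Q_n$ be the polytope $Q$ when $V=\{1,\dots,n\}$, $T=n+1$, and the types are the pairs of ads, drawn uniformly. The instances below are weighted versions of the example in \cite{nsw}. A different reduction from Max-Cut to OBM appears in \cite{ty}.

\begin{theorem}\label{thm:lp}
Let $\beta>\kappa=2\sqrt2-2$. There is $\gamma>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item[(a)] Some weights for $Q_n$ give $\OPT<\beta\,\FR$.
\item[(b)] If a polyhedron $\hat Q\supseteq Q_n$ satisfies $\OPT\ge\beta\max_{z\in\hat Q}w\cdot z$ for all $w\ge0$, then its size is at least $2^{n^\gamma}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $g_e\ge0$ be weights on the pairs, with sum one, and let their maximum cut have weight $1/2+\sigma$. Put $d_j=\frac12\sum_{e\ni j}g_e$, so that $d(V)=1$. Define
\[
b_j(z)=\sum_{i\in N}z_{ij}^j,\qquad a_e(z)=|N|\sum_{j\in e}z_{ej}^{n+1},\qquad
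w\cdot z=\kappa\sum_jd_jb_j(z)+\sum_eg_ea_e(z).
\]
An optimal policy matches some set $S$ of ads in the first $n$ stages, each ad $j$ in stage $j$, and then serves the last pair if it can. Call its vector $z^S$. Its value is $\kappa d(S)+1-g[S]$, where $g[S]$ is the weight of the pairs inside $S$.

By multilinearity, $\sum_{e=\{j,k\}}g_ey_jy_k\ge-2\sigma$ for all $y\in[-1,1]^V$. Taking $y_j=1_{\{j\in S\}}-d(S)$ gives $g[S]\ge d(S)^2-2\sigma$. Therefore
\begin{equation}\label{eq:cut}
\OPT\le1+\kappa^2/4+2\sigma=\kappa(1+\kappa/2)+2\sigma.
\end{equation}
The fractional policy that uses half of each ad in the first $n$ stages earns $1+\kappa/2$. For uniform $g$ we have $\sigma=O(1/n)$, which proves (a).

For (b), consider the vectors $\chi\in[0,1]^N$ for which there are $z,z'\in\hat Q$ with
\[
\chi_e=a_e(z)+a_e(z')-1\quad\text{for all }e,\qquad b_j(z)+b_j(z')=1\quad\text{for all }j.
\]
The choice $z=z^S$, $z'=z^{V\setminus S}$ gives the cut vector of $S$. So this is a relaxation of Max-Cut, and its size is at most twice that of $\hat Q$ plus $O(n^2)$. By \eqref{eq:cut}, each of its points satisfies
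\[
g\cdot\chi=w\cdot z+w\cdot z'-\kappa-1\le\frac{2\,\OPT}{\beta}-\kappa-1\le1-\zeta+5\sigma,
\]
where $\zeta=(2+\kappa)(1-\kappa/\beta)>0$. Also $g\cdot\chi\le1$. The integrality gap is thus at most
\[
\max_{\sigma\ge0}\frac{\min\{1,\,1-\zeta+5\sigma\}}{1/2+\sigma}=\frac1{1/2+\zeta/5}<2.
\]
The theorem of \cite{kmr} now gives (b), after decreasing $\gamma$.
\end{proof}

\section{Conclusions}\label{sec:conc}

We have shown that the optimal online rounding ratio for bipartite matchings lies between $0.821$ and $2\sqrt2-2<0.829$, and that the same holds for the worst-case ratio $\OPT/\FR$. The lower bound is attained by a polynomial-time policy. It exceeds what the dynamic LP can certify, and no LP of polynomial size can improve on it by as much as one percent.

We have not closed the remaining interval. We conjecture that $2\sqrt2-2$ is the correct value of both ratios. Our scheme fixes each ad's new level before it draws the order of the moves, and letting the levels depend on that order is a natural next step.

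Two computational questions also remain. One is whether the fractional relaxation can be solved accurately in time of moderate degree. The other is whether a method not covered by Theorem \ref{thm:lp}, such as semidefinite programming, approximates the optimal policy beyond $2\sqrt2-2$.

\section{Appendix}

\subsection{Remaining Proofs}

\begin{proof}[Proof of Lemma \ref{lem:num}]
By continuity we may assume $X>c$. Let $\nu=(X-P)/c$, which equals $\ln(X/P)$ by \eqref{eq:conj}, and let $r=kP$. Then
\[
P=\frac{c\nu}{e^\nu-1},\qquad X=\frac{c\nu}{1-e^{-\nu}},\qquad r=\frac{c\nu^2}{2\cosh\nu-2}.
\]
Here $P$ and $r$ decrease with $\nu$, and $X$ increases. At $\nu=1.7$ we have $P<0.177<s$, $X<0.97$ and $r>0.367$. So $P>s$ implies $X<1$ and $0.367<r\le c$.

\emph{The second bound.} The inequality $P-s\le(1-X)P/(1-P)$ rearranges to $P(X-P)\le s(1-P)$, that is,
\[
\frac{e^\nu-1-c\nu}{\nu^2}\ge\frac{c^2}{s}.
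\]
The right side is less than $1.2087$. Using $\nu^2\ge2\nu-1$ and $\nu^3\ge3\nu-2$, the left side is at least
\[
\frac{0.535}{\nu}+\frac12+\frac\nu6+\frac{\nu^2}{24}+\frac{\nu^3}{120}
\ \ge\ \frac{0.535}{\nu}+0.275\,\nu+\frac{53}{120}
\ \ge\ 2\sqrt{0.147125}+\frac{53}{120}\ >\ 1.2087.
\]

\emph{The first bound.} The integral equals $-\ln(1-r)/k=P\sum_{n\ge0}r^n/(n+1)$. Multiply the series $\sum_{n\ge0}r^n/(n+1)$ by $1-r/2-r^2/12-r^3/24$. The product has constant term one and no terms in $r$ or $r^2$. For $n\ge3$, its coefficient of $r^n$, multiplied by $n+1$, is
\[
1-\frac{n+1}{2n}-\frac{n+1}{12(n-1)}-\frac{n+1}{24(n-2)}.
\]
This vanishes at $n=3$ and increases with $n$, so the product is at least one. Since $r>0.367$, we have $1/2+r/12+r^2/24\ge\theta:=0.536$. The integral is therefore at least $P/(1-\theta r)$.

As $(1-X)P=P-cr$, it suffices to prove $P-cr\ge(P-s)(1-\theta r)$, or equivalently
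\begin{equation}\label{eq:last}
s\Bigl(\frac1r-\theta\Bigr)+\theta P-c\ge0.
\end{equation}
We use the estimates
\[
\frac cr\ge1+\frac{\nu^2}{12}+\frac{\nu^4}{360},\qquad
\frac Pc\ge1-\frac\nu2+\frac{\nu^2}{12}-\frac{\nu^4}{720}.
\]
The first comes from the series for $\cosh$. The second comes from the expansion
\[
\frac{\nu}{e^\nu-1}=1-\frac\nu2+\sum_{n\ge1}\frac{2\nu^2}{\nu^2+4\pi^2n^2}
\]
and the inequality $y/(1+y)\ge y-y^2$. With $s>0.1789$, the left side of \eqref{eq:last} is at least
\[
0.073-0.1247\,\nu+0.0528\,\nu^2+0.0007\,\nu^4\ \ge\ 0.0723-0.1247\,\nu+0.0542\,\nu^2,
\]
where we used $\nu^4\ge2\nu^2-1$. The last quadratic is positive, because $0.1247^2<0.0156<4\cdot0.0723\cdot0.0542$.
\end{proof}

\end{document}
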